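\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\tail}{\mathrm{tail}}
\newcommand{\wR}{\widetilde{R}}

\title{Self-simulation with invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a self-simulable group, every computable action is a factor of a subshift of finite type (SFT). The known constructions produce SFTs without invariant probability measures, whatever the action. We show that this loss can be avoided. On $F_2 \times F_2$, on $\mathrm{SL}_n(\Z)$ for $n \geq 5$, and on every right-angled Artin group whose graph has no disconnecting clique, each computable action has an SFT cover to which all of its invariant measures lift. In particular, these groups have strongly aperiodic SFTs with invariant measures. The main step is a Higman embedding theorem for modules: over the group ring of such a group, every recursively presented module embeds in a finitely presented one. Among right-angled Artin groups, the condition on the graph is necessary for both results.
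\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finitely generated group. A \emph{$\Gamma$-system} is an action of $\Gamma$ by homeomorphisms on a compact metrizable space. For a finite set $A$, the group acts on $A^\Gamma$ by $(gx)(h) = x(g^{-1}h)$, and the configurations that avoid all translates of finitely many patterns form a \emph{subshift of finite type}, or \emph{SFT}. An \emph{SFT cover} of a system $X$ is a factor map from an SFT onto $X$. It describes $X$ by finitely many local rules.

Hochman \cite{Ho09} proved that every effective $\Z^d$-system can be described in this way, at the price of two additional dimensions. Barbieri, Sablik and Salo \cite{BaSaSa} found that for some groups, such as $F_2 \times F_2$, there is no such price: every effective $\Gamma$-system has an SFT cover over $\Gamma$ itself. They called these groups \emph{self-simulable}. For groups that need not be recursively presented, one uses \emph{relatively effective} systems and speaks of \emph{strong} self-simulability, see Section~\ref{sec:Effective}.

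Call a set of vertices of a graph \emph{disconnecting} if the graph induced on its complement is empty or disconnected. The empty set counts as a clique. Our starting point is the following result.

\begin{theorem*}[Blot and Salo \cite{BlSa}]
A right-angled Artin group is self-simulable if and only if its graph has no disconnecting clique. More generally, consider a graph product of infinite finitely generated groups whose graph is not a clique with exactly one non-amenable vertex group. It is strongly self-simulable if and only if no clique of amenable vertex groups is disconnecting.
\end{theorem*}

One would like a cover to retain the dynamical properties of the system it describes, a problem raised in \cite[Section~9]{BaSaSa}. The covers of \cite{BaSaSa} and \cite{BlSa} lose one of the most basic properties. In both, every $g \in \Gamma$ receives an infinite region in which to compute, and each site lies in boundedly many regions. A subshift that encodes such an assignment has no invariant probability measure. Indeed, if each $g$ sends a unit of mass to every site of its region, then each site sends infinite mass and receives bounded mass, against the mass transport principle \cite{BLPS}. So the ergodic theory of the system cannot be seen in these covers.

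Over an amenable group, invariant measures lift through every factor map, but infinite amenable groups are not strongly self-simulable \cite{BaBlSaSa}. This leaves the question of whether \emph{any} infinite group has SFT covers for all of its effective systems that also lift their invariant measures. To our knowledge this was open, even for $F_2 \times F_2$. We answer it positively, in the following strong form.

\begin{definition}
A factor map $\pi : Y \to X$ is \emph{measure-preserving} if there is a positive, linear, $\Gamma$-equivariant map $E : C(Y) \to C(X)$ with $E(f \circ \pi) = f$ for all $f \in C(X)$. The group $\Gamma$ is \emph{self-simulable with measures} if every relatively effective $\Gamma$-system has a measure-preserving SFT cover.
\end{definition}

Such an $E$ is a relatively invariant measure in the sense of Glasner \cite{Gl75}. If $\mu$ is an invariant probability measure on $X$, then $\mu \circ E$ is an invariant probability measure on $Y$ that projects to $\mu$.

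\subsection{New results on covers with invariant measures}

We identify the vertices of a graph $G$ with the standard generators of the right-angled Artin group $\Gamma_\Z(G)$.

\begin{definition}
\label{def:Bushes}
A group $\Gamma$ \emph{has bushes} if it contains a subgroup $\Delta = \Gamma_\Z(G)$, where $G$ is a finite graph with no disconnecting clique, and it has a finite generating set each element of which commutes with two distinct non-adjacent vertices of $G$.
\end{definition}

\begin{theorem}
\label{th:Main}
Every group that has bushes is self-simulable with measures.
\end{theorem}

The hypothesis is easy to check, and it covers the main families considered in \cite{BaSaSa,BlSa}.

\begin{proposition}
\label{prop:Examples}
The following groups have bushes:
\begin{enumerate}
\item right-angled Artin groups whose graph has no disconnecting clique,
\item the strongly self-simulable graph products in the theorem of Blot and Salo, provided that each amenable vertex group contains $\Z$ and each non-amenable one contains $F_2$,
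\item $\Gamma_1 \times \Gamma_2$, if both factors are finitely generated and contain $F_2$,
\item $\mathrm{SL}_n(\Z)$ for $n \geq 5$, the braid groups on at least $7$ strands, and the mapping class groups of closed orientable surfaces of genus at least $3$.
\end{enumerate}
\end{proposition}

An SFT is \emph{strongly aperiodic} if it is non-empty and the action on it is free.

\begin{corollary}
\label{cor:Aperiodic}
If $\Gamma$ has bushes and decidable word problem, then some strongly aperiodic $\Gamma$-SFT carries an invariant probability measure.
\end{corollary}

\begin{proof}
For $\gamma \neq 1$, let $X_\gamma$ consist of the $x \in \{0,1,2\}^\Gamma$ with $x(h) \neq x(h\gamma)$ for all $h$. No point of $X_\gamma$ is fixed by $\gamma$. The proper $3$-colorings of $\langle \gamma \rangle$ carry a $\langle\gamma\rangle$-invariant measure, and sampling it independently on each left coset gives an invariant measure on $X_\gamma$. Thus $\prod_{\gamma \neq 1} X_\gamma$ is a free system with an invariant measure. It is effective because the word problem is decidable. Any cover given by Theorem~\ref{th:Main} is as required.
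\end{proof}

\subsection{Algebraic consequences}

Higman \cite{Hi61} showed that every recursively presented group embeds in a finitely presented one, and Belyaev \cite{Be78} proved the analogue for rings. For modules over a \emph{fixed} ring, the statement fails for familiar rings. For instance, over a Noetherian ring every submodule of a finitely presented module is finitely presented. Theorem~\ref{th:Main} comes from the fact that it holds for the group rings above.

\begin{theorem}
\label{th:Modules}
Let $\Gamma$ have bushes, and let $\Lambda$ be a finitely generated commutative ring. Then every recursively presented $\Lambda[\Gamma]$-module embeds in a finitely presented $\Lambda[\Gamma]$-module.
\end{theorem}

The module may have countably many generators. If $\Gamma$ is recursively presented, then finitely generated submodules of finitely presented modules are recursively presented, so the theorem characterizes them. For $\Lambda = \F_p$, the dual statement is that a subshift defined by a recursively enumerable set of linear equations is the image, under a linear block map, of one defined by finitely many.

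For right-angled Artin groups we get a complete answer.

\begin{theorem}
\label{th:RAAGs}
Let $G$ be a finite graph, $\Gamma = \Gamma_\Z(G)$, and $\Lambda \neq 0$ a finitely generated commutative ring. The following are equivalent.
\begin{enumerate}
\item $G$ has no disconnecting clique.
\item $\Gamma$ is self-simulable with measures.
\item Every recursively presented $\Lambda[\Gamma]$-module embeds in a finitely presented one.
\end{enumerate}
\end{theorem}

The idea we take from \cite{BlSa} is the \emph{bush} of a group element, the set of generators with which it cannot end. There, bushes mark out the private regions. Here they do not appear in the SFT at all, and serve to prove that a sequence of modules is exact.

Several other ideas are borrowed. Storing more information than the alphabet holds, by a linear map with compact kernel, goes back to Ornstein and Weiss \cite{OrWe87}, and linear substitutes for paradoxical decompositions appear in \cite{BaKi19}. Filtering by the possible last letters of an element is a standard tool for cohomology with group ring coefficients \cite{Da08,JeMe05}. Lemma~\ref{lem:Sums} imitates Higman's calculus of benign subgroups \cite{Hi61}. Running counter machines in modules, with operators like $T + T^{-1}$ as counters, follows Kharlampovich \cite{Kh81}.

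\section{Definitions and conventions}

\subsection{Effective systems and measure-preserving maps}
\label{sec:Effective}

Let $S$ be a finite symmetric generating set of $\Gamma$. An action of the free group $F_S$ on $Z \subset \{0,1\}^\N$ is \emph{effective} if the complement of $Z$ is a recursively enumerable union of cylinders and the generators act by computable maps. Following \cite{BaBlSaSa}, a $\Gamma$-system is \emph{relatively effective} if it is conjugate to the set of points of such a $Z$ that are fixed by the kernel of $F_S \to \Gamma$. For recursively presented groups these are the effective systems. The group is \emph{strongly self-simulable} if all of them have SFT covers.

We use a description by equations. An \emph{expression} is a formal term built with $+$ and $\cdot$ from the constant $\mathbf{1}$ and from variables $(w,k)$, where $w \in S^*$ and $k \in \N$. It defines a function $p : \F_2^{\Gamma \times \N} \to \F_2$, where the variable $(w,k)$ is the function $x \mapsto x(w,k)$. For a set $\mathcal{F}$ of expressions, let
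\[ X_\mathcal{F} = \{ x \in \F_2^{\Gamma \times \N} \;|\; p(g^{-1}x) = 0 \mbox{ for all } g \in \Gamma,\ p \in \mathcal{F} \}, \]
with the action $(gx)(h,k) = x(g^{-1}h,k)$.

\begin{lemma}
\label{lem:Equations}
Every relatively effective system is conjugate to $X_\mathcal{F}$ for a recursively enumerable $\mathcal{F}$.
\end{lemma}

\begin{proof}
Send a point $z$ to $x(g,k) = (g^{-1}z)_k$. This is a conjugacy onto the set of $x$ such that $x(g,\cdot) \in Z$ and $x(gs,\cdot) = s^{-1}x(g,\cdot)$ for all $g \in \Gamma$ and $s \in S$. At $g = 1$, these conditions exclude a recursively enumerable family of cylinders, and the indicator function of a cylinder is given by an expression.
\end{proof}

A composition of measure-preserving maps is measure-preserving. Our examples come from the following observation.

\begin{lemma}
\label{lem:Haar}
Let $\pi : Y \to X$ be a factor map whose fibers are the orbits of a continuous action of a compact group $K$. Suppose that $\Gamma$ acts on $K$ by continuous automorphisms, and that $g(k \cdot y) = g(k) \cdot gy$. Then $\pi$ is measure-preserving.
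\end{lemma}

\begin{proof}
For $f \in C(Y)$, the function $y \mapsto \int_K f(k \cdot y)\,dk$ is continuous and constant on fibers, so it defines $Ef \in C(X)$. The map $E$ is equivariant because automorphisms preserve the Haar probability measure.
\end{proof}

\subsection{Modules}

Let $R = \Lambda[\Gamma]$, and fix a finite set $L \ni \pm 1$ that generates $R$ as a ring. An $R$-module is \emph{recursively presented} if it has a presentation with generators indexed by $\N$ and a recursively enumerable set of relators, whose coefficients are written as integer polynomials in the (non-commuting) elements of $L$. We call a module \emph{embeddable} if it is a submodule of a finitely presented $R$-module.

For $\Lambda = \F_2$, the dual $\widehat{M} = \mathrm{Hom}_{\F_2}(M,\F_2)$ of a countable $R$-module is a compact abelian group, on which $\Gamma$ acts by $(gy)(m) = y(g^{-1}m)$. If $M \subset N$, then restriction $\widehat{N} \to \widehat{M}$ is onto, with kernel $\widehat{N/M}$. If $N$ is finitely presented, with generators $n_1, \ldots, n_k$, then $y \mapsto (y(gn_1), \ldots, y(gn_k))_{g \in \Gamma}$ identifies $\widehat{N}$ with an SFT.

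\subsection{Tails and bushes}

Let $\Delta = \Gamma_\Z(G)$ with $G = (V,E)$. For $\delta \in \Delta$, let $|\delta|$ be its word length, and let $\tail(\delta)$ be the set of $u \in V$ such that some geodesic word for $\delta$ ends in $u^{\pm 1}$. We use two standard facts \cite{Gr90,HeMe95}. First, $\tail(\delta)$ is a clique. Second, a word that is not geodesic contains a subword $u^{\epsilon} w u^{-\epsilon}$ in which all letters of $w$ commute with $u$.

For $\Gamma \geq \Delta$, fix representatives $\gamma$ of the left cosets of $\Delta$. For $g = \gamma\delta$, put $|g| = |\delta|$, and define the \emph{bush} of $g$ by
\[ \bB(g) = V \setminus \tail(\delta). \]
For a clique $\sigma$, write $\Delta_\sigma$ for the free abelian group that it generates. The next lemma is the combinatorial input of \cite{BlSa}.

\begin{lemma}
\label{lem:Bushes}
Suppose that $G$ has no disconnecting clique.
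\begin{enumerate}
\item Every bush is connected and contains an edge. It contains at least one of any two distinct non-adjacent vertices.
\item If $\sigma$ is a clique, each left coset of $\Delta_\sigma$ contains exactly one element $g$ with $\sigma \subset \bB(g)$. This element is strictly shorter than all others in the coset.
\item The neighbors of a vertex never form a clique.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A bush is the complement of a clique $C$, which gives all the assertions except the existence of an edge. Suppose it is a single vertex $v$. If some $p \in C$ is not adjacent to $v$, then $C \setminus \{p\}$ is disconnecting. Otherwise $V$ is a clique, and it is disconnecting.

(2) A shortest element $g$ of the coset satisfies $\sigma \subset \bB(g)$. For $1 \neq h \in \Delta_\sigma$, the concatenation of geodesic words for the $\Delta$-part of $g$ and for $h$ is geodesic, since a cancellation would put a vertex of $\sigma$ in the tail. So $gh$ is longer than $g$, and $\sigma \not\subset \bB(gh)$.

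(3) Otherwise, either the neighbors separate the vertex from the rest of the graph, or $V$ is a clique.
\end{proof}

\subsection{Conventions}

Modules are left modules, polynomial variables are central, and $0 \in \N$.

\section{Embedding recursively presented modules}

In this section we prove Theorem~\ref{th:Modules}. Fix $\Gamma$, $\Delta$ and $G$ as in Definition~\ref{def:Bushes}, and a symmetric generating set $S$ with the property stated there. Fix also an orientation of each edge of $G$.

\subsection{Warmup}

We first describe the plan in terms of configurations. Nothing in this subsection is used in the proofs.
\begin{enumerate}
\item We need infinitely many bits $x_n(g)$ at each site, and we cannot reserve a ray for each $g$. Instead we let all sites share the rays. For non-adjacent vertices $a$ and $b$, we put
\[ x_n(g) = \xi_a(ga^n) + \xi_b(gb^n). \]
Every array $x$ comes from some $\xi_a, \xi_b \in \F_2^\Gamma$. The solutions form a coset of a compact group, so there is a canonical random one.

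\item If $s$ commutes with $a$ and $b$, then the rays from $g$ and from $gs$ run side by side. So finitely many local equations can relate $x_n(g)$ to $x_n(gs)$ for all $n$.

\item Different generators call for different pairs $a,b$. Hence we must be able to certify locally that a sum $\sum_{u \in V} \xi_u(gu^n)$ vanishes for all $g$ and $n$. It does vanish if its terms cancel in pairs along the diagonals of the planes spanned by the edges of $G$. Because bushes are connected, every vanishing sum has such a certificate.

\item The same planes carry two-counter machines, which impose any recursively enumerable family of linear equations.
\end{enumerate}
Non-linear equations need one more idea, which is the subject of Section~\ref{sec:Cover}.

\subsection{The bush complex}

\begin{lemma}
\label{lem:Private}
Let $\Sigma$ be a finite family of cliques such that every bush contains a member of $\Sigma$. Let $W$ be a $\Lambda$-module, equipped for each $\sigma \in \Sigma$ with a $\Lambda$-linear action of $\Delta_\sigma$. Then the natural map
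\[ R \otimes_\Lambda W \longrightarrow \bigoplus_{\sigma \in \Sigma} R \otimes_{\Lambda[\Delta_\sigma]} W \]
is injective.
\end{lemma}

\begin{proof}
Let $\sum_g g \otimes w_g \neq 0$. Choose $g$ of maximal length with $w_g \neq 0$, and choose $\sigma \in \Sigma$ inside $\bB(g)$. By Lemma~\ref{lem:Bushes}(2), $g$ is the only element of $g\Delta_\sigma$ in the support. So the image has a non-zero component in the summand of $R \otimes_{\Lambda[\Delta_\sigma]} W$ that corresponds to this coset.
\end{proof}

Let $\wR = R[T^{\pm 1}]$. For a clique $\sigma$, let
\[ I_\sigma = \wR \Big/ \sum_{u \in \sigma} \wR\,(T-u) = R \otimes_{\Lambda[\Delta_\sigma]} \Lambda[T^{\pm 1}], \]
where every $u \in \sigma$ acts on $\Lambda[T^{\pm 1}]$ as $T$. Write $[g]_\sigma$ for the image of $g \in \Gamma$. By Lemma~\ref{lem:Bushes}(2), the elements $[g]_\sigma$ with $\sigma \subset \bB(g)$ form a basis of $I_\sigma$ over $\Lambda[T^{\pm 1}]$. If $\sigma \not\subset \bB(g)$, then $[g]_\sigma$ is a power of $T$ times the basis element given by a strictly shorter element of $g\Delta_\sigma$.

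As $R$-modules, $I_u \cong R$ for a vertex $u$, and $I_e \cong R/R(u-v)$ for an edge $e = (u,v)$. The second isomorphism uses that $u$ and $v$ commute. In particular, these modules are finitely presented over $R$.

Consider the $\wR$-linear maps
\begin{equation}
\label{eq:Complex}
0 \longrightarrow \wR \stackrel{\iota}{\longrightarrow} \bigoplus_{u \in V} I_u \stackrel{\partial}{\longrightarrow} \bigoplus_{e \in E} I_e.
\end{equation}
Here $\iota(1) = \sum_u [1]_u$, and the component of $\partial z$ at $e = (u,v)$ is the image of $z_v$ minus the image of $z_u$ in $I_e$.

\begin{lemma}
\label{lem:Exact}
The sequence \eqref{eq:Complex} is exact. Moreover, if $a \neq b$ are non-adjacent, then $[1]_a + [1]_b \in I_a \oplus I_b$ has zero annihilator in $\wR$.
\end{lemma}

\begin{proof}
Both injectivity statements follow from Lemmas~\ref{lem:Private} and~\ref{lem:Bushes}(1), and clearly $\partial\iota = 0$. Let $0 \neq z \in \ker \partial$, and write
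\[ z = \sum_{g} \sum_{u \in \bB(g)} c_{g,u}[g]_u, \qquad c_{g,u} \in \Lambda[T^{\pm 1}]. \]
Let $\ell$ be the maximal length of an element $g$ that occurs in this sum. Take $g$ of length $\ell$ and an edge $e = (u,v)$ in $\bB(g)$. All other elements of $g\Delta_e$ are longer than $\ell$, so the coefficient of $[g]_e$ in $\partial z$ is $c_{g,v} - c_{g,u}$. Hence $c_{g,u} = c_{g,v}$.

Since $\bB(g)$ is connected, $c_{g,u}$ takes a single value $c_g$ for $u \in \bB(g)$. Now $z - \iota(\sum_{|g| = \ell} c_g g)$ lies in $\ker \partial$ and involves only elements shorter than $\ell$. By induction on $\ell$, it is in the image of $\iota$, and so is $z$.
\end{proof}

\subsection{Relations along a ray}

Call an $\wR$-module \emph{small} if it is finitely presented over $R$. For $U \subset V$, an element $m$ of an $\wR$-module is \emph{$U$-split} if
\[ m = \sum_{u \in U} \xi_u \quad \mbox{with} \quad T\xi_u = u\xi_u \mbox{ for all } u \in U. \]
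We say \emph{split} for $V$-split. Split elements form a $\Lambda[T^{\pm 1}]$-submodule, and homomorphisms send split elements to split elements. In this subsection, all embeddings between $\wR$-modules are $\wR$-linear.

\begin{claim}
\label{cl:Kill}
If $N$ is small and $m \in N$ is split, then $N/\wR m$ embeds in a small module.
\end{claim}

\begin{proof}
Write $m = \sum_u \xi_u$ as above, and define $\alpha : \bigoplus_u I_u \to N$ by $[1]_u \mapsto \xi_u$. Let $N'$ be the quotient of $N \oplus \bigoplus_e I_e$ by the image of $(\alpha, -\partial)$. This image is finitely generated over $R$, so $N'$ is small. The kernel of $N \to N'$ is $\alpha(\ker\partial)$. By Lemma~\ref{lem:Exact}, this equals $\alpha(\iota(\wR)) = \wR m$.
\end{proof}

\begin{claim}
\label{cl:Split}
Let $N$ be small, and let $m$ lie in the $\wR$-submodule generated by the split elements of $N$. Then $N$ embeds in a small module in which $m$ is split.
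\end{claim}

\begin{proof}
The element $m$ is obtained from split elements by finitely many additions and multiplications by elements of $\Lambda[T^{\pm 1}]$ and of $S$. By induction, it is enough to treat $m = sm'$ with $m'$ split and $s \in S$.

Choose distinct non-adjacent vertices $a,b$ that commute with $s$. The element $r = m' - [1]_a - [1]_b$ of the small module $N \oplus I_a \oplus I_b$ is split. By Claim~\ref{cl:Kill}, the quotient by $\wR r$ embeds in a small module $N'$. By the second part of Lemma~\ref{lem:Exact}, we have $\wR r \cap N = 0$, so $N$ embeds in $N'$.

In $N'$ we have $m' = \xi_a + \xi_b$ with $T\xi_a = a\xi_a$ and $T\xi_b = b\xi_b$. Since $s$ commutes with $a$ and $b$, the sum $s\xi_a + s\xi_b$ shows that $sm'$ is split.
\end{proof}

\begin{lemma}
\label{lem:Ray}
Every finitely presented $\wR$-module embeds in a small module.
\end{lemma}

\begin{proof}
We show, by induction on the number of relators, that there is such an embedding under which the generators become split. For a free module, use a direct sum of copies of $\iota$.

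Now let $M \subset N$ be such an embedding, and let $r \in M$. By Claim~\ref{cl:Split}, we may enlarge $N$ so that $r$ is split. Then $M/\wR r$ is a submodule of $N/\wR r$, which embeds in a small module by Claim~\ref{cl:Kill}. The generators remain split.
\end{proof}

We need a one-sided version. The ring $\Z[T^{\pm 1}]$ is a free module, with basis $1,T$, over the polynomial ring generated by $T + T^{-1}$.

\begin{corollary}
\label{cor:Ray}
Let $N$ be a finitely presented $R$-module, $\theta$ an $R$-endomorphism of $N$, and $r \in N$. Then $N / \sum_{n \in \N} R\,\theta^n r$ is embeddable.
\end{corollary}

\begin{proof}
View $N$ as a module over the polynomial ring $R[\theta]$. It is finitely presented: add to its relators over $R$ one relator for each generator, expressing the image of that generator under $\theta$. So the quotient $M$ in the statement is also finitely presented over $R[\theta]$.

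Embed the polynomial ring in $\wR$ by $\theta \mapsto T + T^{-1}$. Then $\wR \otimes_{R[\theta]} M$ is a finitely presented $\wR$-module, and it contains $M$ by freeness. Apply Lemma~\ref{lem:Ray}.
\end{proof}

\begin{lemma}
\label{lem:Sums}
Let $K_1, K_2$ be submodules of a finitely generated $R$-module $N$. If $N/K_1$ and $N/K_2$ are embeddable, then so is $N/(K_1 + K_2)$.
\end{lemma}

\begin{proof}
Let $N/K_i \subset N_i$ with $N_i$ finitely presented. The submodule $D = \{(n + K_1, -n + K_2) \;|\; n \in N\}$ is finitely generated, so $(N_1 \oplus N_2)/D$ is finitely presented. It contains $(N/K_1 \oplus N/K_2)/D \cong N/(K_1 + K_2)$.
\end{proof}

\subsection{Relations in a quarter plane}

\begin{lemma}
\label{lem:Plane}
Let $W$ be a finitely presented module over the polynomial ring $\Lambda[\theta_1,\theta_2]$, and let $F = R \otimes_\Lambda W$. Let $K \subset F$ be a finite sum of submodules of the form $R[\theta_1]r$ or $R[\theta_2]r$, with $r \in F$. Then $F/K$ is embeddable.
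\end{lemma}

\begin{proof}
Put $\theta_i = T_i + T_i^{-1}$ and $W' = \Lambda[T_1^{\pm 1}, T_2^{\pm 1}] \otimes_{\Lambda[\theta_1,\theta_2]} W$. This module is finitely presented over $\Lambda[T_1^{\pm 1}, T_2^{\pm 1}]$ and contains $W$. For each edge $e = (u,v)$, let $u$ and $v$ act on $W'$ as $T_1$ and $T_2$. Then
\[ N = \bigoplus_{e \in E} R \otimes_{\Lambda[\Delta_e]} W' \]
is finitely presented over $R$. The operators $\theta_1,\theta_2$ act on the factors $W'$, and so define $R$-endomorphisms of $N$.

Every bush contains an edge, so Lemma~\ref{lem:Private} gives an embedding $F \subset R \otimes_\Lambda W' \subset N$ that commutes with both $\theta_i$. By Corollary~\ref{cor:Ray} and Lemma~\ref{lem:Sums}, $N/K$ is embeddable. It contains $F/K$.
\end{proof}

\subsection{The computation module}

A \emph{two-counter machine} has finitely many states, one of which is final, and two counters with values in $\N$. Each non-final state $q$ carries one instruction, of one of two kinds:
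\begin{itemize}
\item add one to counter $i$ and go to $q'$;
\item if counter $i$ is positive, subtract one from it and go to $q'$, and otherwise go to $q''$.
\end{itemize}
Let $\nu(x)$ be the exponent of $2$ in an integer $x \geq 1$.

\begin{lemma}[Minsky {\cite[Section~14.1]{Mi67}}]
\label{lem:Minsky}
For every total recursive $f : \N \to \N$, there is a two-counter machine with the following property. Started with counters $(x,0)$, where $x \geq 1$, it halts with counters $(x',0)$, where $x' \geq 1$ and $\nu(x') = f(\nu(x))$. If $x$ is a power of $2$, then so is $x'$.
\end{lemma}

The statement is usually made for powers of $2$ only, and the same construction gives this version. Minsky stores the registers of a register machine as the exponents of finitely many primes $2, 3, \ldots$ in the first counter, and never alters the factor coprime to these primes. Apply this to a register machine that replaces its first register $n$ by $f(n)$, and that clears its other registers at the start and at the end.

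\begin{proof}[Proof of Theorem~\ref{th:Modules}]
Let $M$ be recursively presented. We first normalize its presentation. Take one generator for each formal term built from $0$ and the given generators by the operations $(\tau,\tau') \mapsto \tau + \lambda\tau'$, $\lambda \in L$. Number these generators effectively as $m_0, m_1, \ldots$, with $m_0$ corresponding to the term $0$. The relations that define the terms have the form $m_i = m_j + \lambda m_k$. So do the relations $m_i = m_0 + m_0$, which we impose for $i = 0$ and for the terms that spell the given relators. We add the redundant relations $m_0 = m_0 + \lambda m_0$, so that every $\lambda \in L$ occurs. Thus there are total recursive functions $f_{\lambda,1}, f_{\lambda,2}, f_{\lambda,3}$ such that $M$ is presented by
\begin{equation}
\label{eq:Normal}
m_{f_{\lambda,1}(n)} = m_{f_{\lambda,2}(n)} + \lambda\, m_{f_{\lambda,3}(n)} \qquad (\lambda \in L,\ n \in \N).
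\end{equation}

Take a machine for each $f_{\lambda,k}$ as in Lemma~\ref{lem:Minsky}, with initial state $q_{\lambda,k}$. Let these machines share their final state $q_\infty$, and no other state. Let $W$ be the $\Lambda[\theta_1,\theta_2]$-module with one generator $e_q$ for each state, and the following relations:
\begin{itemize}
\item $e_q = \theta_i e_{q'}$ for each instruction of the first kind,
\item $\theta_i e_q = e_{q'}$ for each instruction of the second kind.
\end{itemize}
Write $\langle q,x_1,x_2 \rangle$ for $\theta_1^{x_1}\theta_2^{x_2}e_q \in F = R \otimes_\Lambda W$. Let $K \subset F$ be the sum of the following submodules:
\begin{itemize}
\item $R[\theta_{3-i}]\,(e_q - e_{q''})$ for each instruction of the second kind,
\item $R[\theta_1]\,\theta_1(e_{q_{\lambda,1}} - e_{q_{\lambda,2}} - \lambda e_{q_{\lambda,3}})$ for each $\lambda \in L$.
\end{itemize}
By Lemma~\ref{lem:Plane}, $F/K$ is embeddable. As an $R$-module, it is generated by the configurations $\langle q,x_1,x_2 \rangle$ and is presented by two families of relations. The first says that each non-final configuration equals its successor. The second is
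\begin{equation}
\label{eq:Start}
\langle q_{\lambda,1},x,0 \rangle = \langle q_{\lambda,2},x,0 \rangle + \lambda \langle q_{\lambda,3},x,0 \rangle \qquad (\lambda \in L,\ x \geq 1).
\end{equation}

Define $\varphi : M \to F/K$ by $m_n \mapsto \langle q_\infty, 2^n, 0 \rangle$. It is well defined: running the three machines in \eqref{eq:Start} with $x = 2^n$ gives the image of \eqref{eq:Normal}.

Define $\psi : F/K \to M$ as follows. A configuration whose run reaches $\langle q_\infty, x, 0 \rangle$ with $x \geq 1$ is sent to $m_{\nu(x)}$, and all other configurations are sent to $0$. A configuration and its successor have the same image, and \eqref{eq:Start} is sent to \eqref{eq:Normal} with $n = \nu(x)$. So $\psi$ is well defined. Since $\psi\varphi$ is the identity, $M$ embeds in $F/K$.
\end{proof}

\section{Measure-preserving covers}
\label{sec:Cover}

We now prove Theorem~\ref{th:Main}. Let $R = \F_2[\Gamma]$. Since $G$ has two non-adjacent vertices, $\Gamma$ contains a free group of rank $4$. Fix a basis $w_{11}, w_{12}, w_{21}, w_{22}$ of such a subgroup.

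\subsection{Infinitely many products from four}

Theorem~\ref{th:Modules} lets us impose any recursively enumerable family of linear equations. We also need infinitely many multiplications at each site, whereas an SFT can check only finitely many. We will write each factor as a sum of two bits, in such a way that each of the four resulting pairs of bits can be read at a common site.

Let $D$ be the $R$-module with generators $\xi_1, \xi_2, \xi'_1, \xi'_2$ and relations
\begin{equation}
\label{eq:D}
w_{i1}^n \xi_i = w_{i2}^n \xi_i, \qquad w_{1j}^n \xi'_j = w_{2j}^n \xi'_j \qquad (i,j \in \{1,2\},\ n \in \N).
\end{equation}
Put
\[ a_n = w_{11}^n \xi_1 + w_{22}^n \xi_2, \qquad a'_n = w_{11}^n \xi'_1 + w_{22}^n \xi'_2. \]
By \eqref{eq:D}, we have $w_{ii}^n\xi_i = w_{ij}^n\xi_i$ and $w_{jj}^n\xi'_j = w_{ij}^n\xi'_j$. Hence, for all $\zeta \in \widehat{D}$, $g \in \Gamma$ and $n \in \N$,
\begin{equation}
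\label{eq:Product}
\zeta(ga_n)\,\zeta(ga'_n) = \sum_{i,j} \zeta(gw_{ij}^n\xi_i)\,\zeta(gw_{ij}^n\xi'_j).
\end{equation}
Each term on the right is a product of two bits at the single site $gw_{ij}^n$. The next claim says that the factors on the left can nevertheless be prescribed freely.

\begin{claim}
\label{cl:Free}
The elements $a_n, a'_n$, $n \in \N$, are a basis of a free submodule $D_0 \subset D$.
\end{claim}

\begin{proof}
The module $D$ is the direct sum of the submodule generated by $\xi_1,\xi_2$ and the one generated by $\xi'_1,\xi'_2$. By symmetry, it suffices to show that the $a_n$ are independent.

Let $A_i = \langle w_{i1}, w_{i2} \rangle$, and let $P_i$ be the kernel of the homomorphism $A_i \to \Z$ that sends both generators to $1$. There is a homomorphism $\rho_i : D \to \F_2[\Gamma/P_i]$ that sends $\xi_i$ to the coset $P_i$ and the other three generators to $0$. It sends $ga_n$ to the coset $gw_{ii}^nP_i$, which is contained in $gA_i$.

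Let $J \subset \Gamma \times \N$ be finite and non-empty. Consider the graph with vertex set $\Gamma/A_1 \sqcup \Gamma/A_2$ and an edge from $gA_1$ to $gA_2$ for each $g \in \Gamma$. It is a disjoint union of Bass--Serre trees of the free product $A_1 * A_2$. The edges $g$ that occur in $J$ form a finite forest, which has a leaf. So there are $(g,n) \in J$ and $i$ such that $g$ is the only element of $gA_i$ that occurs in $J$.

The cosets $gw_{ii}^kP_i$, $k \in \N$, are distinct. Therefore $gw_{ii}^nP_i$ has coefficient $1$ in $\rho_i(\sum_{(h,k) \in J} ha_k)$, and this sum is not zero.
\end{proof}

\subsection{The cover}

By Lemma~\ref{lem:Equations}, we have to cover $X = X_\mathcal{F}$ for a recursively enumerable $\mathcal{F}$. Let $(p_n,q_n)_{n \in \N}$ be a computable list of all pairs of expressions.

Let $M$ be the $R$-module generated by $\xi_1, \xi_2, \xi'_1, \xi'_2$, four elements $\eta_{ij}$, and one element $z_p$ for each expression $p$. Its relations are \eqref{eq:D} and the following, where $\epsilon$ is the empty word.
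\begin{enumerate}
\item $z_{(w,k)} = w\,z_{(\epsilon,k)}$ for all variables $(w,k)$, and $z_{p+q} = z_p + z_q$ for all $p,q$.
\item $z_p = 0$ for all $p \in \mathcal{F}$.
\item $z_{p_n} = a_n$ and $z_{q_n} = a'_n$ for all $n$.
\item $z_{p_n \cdot q_n} = \sum_{i,j} w_{ij}^n \eta_{ij}$ for all $n$.
\end{enumerate}
This is a recursive presentation. Let $Y_0$ be the set of $y \in \widehat{M}$ such that
\begin{equation}
\label{eq:Rules}
y(gz_\mathbf{1}) = 1 \quad \mbox{and} \quad y(g\eta_{ij}) = y(g\xi_i)\,y(g\xi'_j) \qquad (g \in \Gamma,\ i,j \in \{1,2\}).
\end{equation}
It is closed and invariant. Define a continuous equivariant map $\beta : Y_0 \to \F_2^{\Gamma \times \N}$ by $\beta(y)(g,k) = y(gz_{(\epsilon,k)})$.

\begin{claim}
\label{cl:Sound}
If $y \in Y_0$ and $x = \beta(y)$, then $y(gz_p) = p(g^{-1}x)$ for all $g \in \Gamma$ and all expressions $p$. In particular, $x \in X$.
\end{claim}

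\begin{proof}
We use induction on $p$. The constant is handled by \eqref{eq:Rules}, and variables and sums by relation~1. For a product, apply \eqref{eq:Product} to the composition of $y$ with the natural map $D \to M$. Together with relations~3 and~4 and with \eqref{eq:Rules}, this gives
\[ y(gz_{p_n})\,y(gz_{q_n}) = \sum_{i,j} y(gw_{ij}^n\eta_{ij}) = y(gz_{p_n \cdot q_n}). \]
The last assertion now follows from relation~2.
\end{proof}

\begin{claim}
\label{cl:Complete}
The map $\beta : Y_0 \to X$ is a measure-preserving factor map.
\end{claim}

\begin{proof}
Let $Y_1$ be the set of pairs $(x,\zeta) \in X \times \widehat{D}$ such that
\[ \zeta(ga_n) = p_n(g^{-1}x) \quad \mbox{and} \quad \zeta(ga'_n) = q_n(g^{-1}x) \qquad (g \in \Gamma,\ n \in \N). \]
Send $y \in Y_0$ to the pair formed by $\beta(y)$ and the composition of $y$ with $D \to M$. By Claim~\ref{cl:Sound} and relation~3, this is a continuous equivariant map $Y_0 \to Y_1$. It is injective, because Claim~\ref{cl:Sound} and \eqref{eq:Rules} recover $y$ from the pair.

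It is also surjective. Given $(x,\zeta) \in Y_1$, let $y$ agree with $\zeta$ on the translates of the $\xi_i$ and $\xi'_j$, and put
\[ y(gz_p) = p(g^{-1}x), \qquad y(g\eta_{ij}) = \zeta(g\xi_i)\,\zeta(g\xi'_j). \]
These values satisfy all translates of the relations of $M$. This holds for \eqref{eq:D} because $\zeta \in \widehat{D}$, for relations~1 and~2 because $x \in X$, for relation~3 by the definition of $Y_1$, and for relation~4 by \eqref{eq:Product}. So $y \in \widehat{M}$, and \eqref{eq:Rules} holds by construction.

Thus $Y_0$ is conjugate to $Y_1$, and $\beta$ becomes the projection onto $X$. By Claim~\ref{cl:Free}, the condition defining $Y_1$ prescribes, for each $x$, a well-defined linear form on $D_0$. Its extensions to $D$ form a coset of the compact group $\widehat{D/D_0}$. So the projection is onto, and Lemma~\ref{lem:Haar} applies to the action of this group by translation of $\zeta$.
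\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Main}]
By Theorem~\ref{th:Modules}, $M$ is a submodule of a finitely presented module $N$. Let $Y \subset \widehat{N}$ be the preimage of $Y_0$ under restriction. The rules \eqref{eq:Rules} involve the translates of nine elements of $N$, each of which is a finite sum of translates of the generators of $N$. So they are local rules on the SFT $\widehat{N}$, and $Y$ is an SFT.

The restriction map $Y \to Y_0$ is onto, and its fibers are the cosets of $\widehat{N/M}$ in $Y$. It is measure-preserving by Lemma~\ref{lem:Haar}. Composing it with $\beta$ gives a measure-preserving SFT cover of $X$.
\end{proof}

\section{Proofs of Proposition~\ref{prop:Examples} and Theorem~\ref{th:RAAGs}}

\begin{proof}[Proof of Proposition~\ref{prop:Examples}]
Item 1 follows from Lemma~\ref{lem:Bushes}(3).

For item 2, let $H$ be the defining graph. Form $G$ by replacing each non-amenable vertex with two non-adjacent copies, each having the neighbors of the original. The group $\Gamma_\Z(G)$ is a graph product over $H$ of subgroups $\Z$ and $F_2$ of the vertex groups, so it embeds in $\Gamma$ by the normal form theorem \cite{Gr90}.

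Let $C$ be a clique of $G$, and let $C_0$ be the set of its amenable vertices. Then $H \setminus C_0$ is connected. It has at least two vertices: otherwise, the argument of Lemma~\ref{lem:Bushes}(1) would show that $H$ is a clique with at most one non-amenable vertex, which the hypotheses exclude. The graph $G \setminus C$ is obtained from $H \setminus C_0$ by doubling some vertices, so it is connected too. Finally, the vertex group at $v$ commutes with all neighbors of a copy of $v$ in $G$, and Lemma~\ref{lem:Bushes}(3) applies.

For items 3 and 4, take for $G$ the $4$-cycle. Two commuting free groups of rank $2$ intersect trivially, so they generate $\Gamma_\Z(G) = F_2 \times F_2$. It therefore suffices to find two such subgroups and a finite generating set whose elements each centralize one of them. This is immediate for item 3. In the remaining cases, freeness follows from that of the group generated by the squares of the two elementary matrices in $\mathrm{SL}_2(\Z)$.
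\begin{itemize}
\item In $\mathrm{SL}_n(\Z)$, use $\langle e_{12}^2, e_{21}^2 \rangle$ and $\langle e_{34}^2, e_{43}^2 \rangle$, and the generators $e_{in}, e_{ni}$ for $i < n$.
\item In the braid group on $n$ strands, use $\langle \sigma_1^2, \sigma_2^2 \rangle$ and $\langle \sigma_{n-2}^2, \sigma_{n-1}^2 \rangle$, and the generators $\sigma_i$.
\item In a mapping class group, use the Lickorish generators \cite[Chapter~4]{FaMa12}, and the squares of the two twists in the first handle and of the two in the last handle. In genus at least $3$, no Lickorish curve meets both of these pairs of curves. \qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:RAAGs}]
Condition 1 implies conditions 2 and 3 by Proposition~\ref{prop:Examples} and Theorems~\ref{th:Main} and~\ref{th:Modules}. Condition 2 implies self-simulability, and hence condition 1 by the theorem of Blot and Salo.

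It remains to show that condition 3 fails if $C$ is a disconnecting clique. The argument is a linear form of the mirror shift argument used in \cite{BaBlSaSa}. The ring $R_C = \Lambda[\Delta_C]$ is Noetherian. If $C = V$, the free module of countably infinite rank is therefore not embeddable.

Otherwise, write $V \setminus C = V_1 \sqcup V_2$, with both parts non-empty and no edges between them. Then $\Gamma = \Gamma_1 *_{\Delta_C} \Gamma_2$, where $\Gamma_i = \langle V_i \cup C \rangle$. Choose $a \in V_1$ and $b \in V_2$. Let $M = \Lambda[t^{\pm 1}]$, where $a$ and $b$ act as $t$ and the other vertices act trivially. This module is recursively presented. Suppose that $M \subset N = R^k/K$, with $K$ generated by $r_1, \ldots, r_l$.

Let $\Omega$ be the set of elements whose normal form in the amalgam begins with a syllable from $\Gamma_1 \setminus \Delta_C$. It is invariant under left multiplication by $\Delta_C$. An edge of the right Cayley graph that leaves $\Omega$ has an endpoint in $\Delta_C$. So for every finite $Q \subset \Gamma$, the elements $g$ for which $gQ$ meets both $\Omega$ and its complement lie in finitely many cosets $\Delta_C h$.

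Let $P : R^k \to R^k$ be the $R_C$-linear map that erases the coefficients outside $\Omega$. For $g$ outside finitely many cosets $\Delta_C h$, each $P(gr_j)$ equals $0$ or $gr_j$. Hence the image of $P(K)$ in $N$ is a finitely generated $R_C$-module $N_0$.

Let $m \in R^k$ represent $1 \in M$. For all large $n$, the vector $a^n m$ is supported in $\Omega$, and $b^n m$ is supported outside $\Omega$. Their difference lies in $K$, so $a^n m = P(a^n m - b^n m) \in P(K)$. Thus $t^n \in N_0$ for all large $n$. Since $\Delta_C$ acts trivially on $M$, these elements generate an $R_C$-submodule of $N_0$ that is not finitely generated. This contradicts the fact that $R_C$ is Noetherian.
\end{proof}

\section{Questions}

Our proof uses elements of infinite order and free subgroups. It therefore does not reach all the graph products of \cite{BlSa}. For example, it does not treat the direct product of two non-amenable torsion groups.

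\begin{question}
Is every strongly self-simulable group self-simulable with measures?
\end{question}

Section~\ref{sec:Cover} uses only a free subgroup of $\Gamma$ and the conclusion of Theorem~\ref{th:Modules} for $\Lambda = \F_2$. So every further group ring with this embedding property, over a group containing $F_2$, gives another positive instance.

\begin{question}
For which finitely generated groups $\Gamma$ does every recursively presented $\F_2[\Gamma]$-module embed in a finitely presented one? Is this true of $\mathrm{SL}_3(\Z)$?
\end{question}

Finally, we lift every invariant measure, but we do not control how many lifts it has.

\begin{question}
Does every uniquely ergodic effective action of $F_2 \times F_2$ have a uniquely ergodic SFT cover?
\end{question}

\end{document}
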